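# Apollonian curvatures in short intervals and sparse progressions

Claude

*Autonomous unpublished manuscript*

**Summary:** We prove that a primitive integral Apollonian circle packing satisfies the local to global principle, up to a power-saving exceptional set, along *every* arithmetic progression in $[1,X]$ with at least $X^{2/3+\tau}$ terms. In particular, almost all admissible primes in every interval $[X,X+X^{2/3+\tau}]$ are curvatures. In place of the circle method, we use a second moment evaluated by the spectral theory of congruence surfaces.

## Introduction

Let $P$ be a bounded, primitive, integral Apollonian circle packing. The curvatures $v=(v_1,\dots,v_4)$ of four mutually tangent circles form a zero of
$$Q(v)=2(v_1^2+\dots+v_4^2)-(v_1+\dots+v_4)^2 .$$
Let $S_j$ be the reflection replacing $v_j$ by $2\sum_{i\ne j}v_i-v_j$, and let $\Gamma$ be the free group of words of even length in $S_1,\dots,S_4$. If $v_0$ is one quadruple of $P$, the curvatures of $P$ are the entries of the vectors in $\Gamma v_0$. An integer is *admissible* if, for every modulus, it is congruent to some curvature. By [F], this is a condition modulo 24.

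The local to global conjecture of [GLMWY] and [F-S] predicted that all large admissible integers are curvatures. Starting from an observation of Sarnak [S], Bourgain and Fuchs [B-F] obtained a positive proportion of the integers, and Bourgain [B] a positive proportion of the primes. Bourgain and Kontorovich [B-K] then showed that at most $O(X^{1-\eta})$ admissible integers up to $X$ are missing, for a small $\eta>0$. See [FSZ] for other packings. Haag, Kertzer, Rickards and Stange [HKRS] found that many packings omit entire families $un^2$ or $un^4$. Their corrected conjecture allows only finitely many further exceptions.

These density theorems are averages over the whole range $[1,X]$. They do not prevent the missing integers from making up almost all of an interval of length $X^{1-\eta}$, or of a residue class to a modulus of size $X^{\eta}$. Our main result excludes such concentration down to the scale $X^{2/3}$.

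**Theorem 1.** *There is an absolute constant $c>0$ with the following property. Let $0<\tau\le\frac13$, and suppose that $P$ has a quadruple with entries at most $X^{c\tau}$ in absolute value. If $\mathcal A\subset[1,X]$ is any arithmetic progression of $L\ge X^{2/3+\tau}$ integers, then*
$$\#\{n\in\mathcal A:\ n\text{ is admissible but not a curvature of }P\}\ll_\tau LX^{-c\tau}.$$

There is no condition on the common difference or the first term, and the implied constant does not depend on the packing. The theorem covers all intervals of length $X^{2/3+\tau}$, all residue classes to moduli up to $X^{1/3-\tau}$, and the intermediate cases. For primes it gives the following.

**Theorem 2.** *Fix $P$ and $\theta>\frac23$, and let $s$ be the number of admissible reduced classes modulo 24. For $X^\theta\le H\le X$, the number of primes in $[X,X+H]$ that are curvatures of $P$ is $\big(\frac s8+o(1)\big)H/\log X$.*

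To our knowledge, such statements were previously available only for lengths exceeding $X^{1-\eta}$. The corrected conjecture itself is not settled here, since a second moment cannot reach individual integers.

As in [B] and [B-K], we average over a family of binary quadratic forms. The correlation of two forms along $\mathcal A$ is a count of integral $2\times2$ matrices of fixed determinant, and $\frac23$ is Selberg's exponent for the hyperbolic circle problem.

Our treatment of this count follows the method of Duke, Friedlander and Iwaniec [DFI], as developed by Grimmelt and Merikoski [G-M1]. The latter evaluate $\sum d(n)d(n+h)$ in progressions to squarefree moduli up to $X^{0.281}$, and up to $X^{1/3-\varepsilon}$ under Selberg's eigenvalue conjecture. We need all moduli in the full range unconditionally. To achieve this we bound the exceptional spectrum by counting lattice points, an idea of Sarnak and Xue [S-X] that is also used in [G-M2]. The other task is to control the singular series on a single residue class of arbitrary large modulus.

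The forms are those of [S]. For a quadruple $v$ put $a=v_1$ and
$$f_v(x)=Ax_1^2+2Bx_1x_2+Cx_2^2,\qquad A=v_1+v_2,\quad 2B=v_1+v_2-v_3+v_4,\quad C=v_1+v_4 .$$
Then $B\in\mathbb Z$, $AC-B^2=a^2\neq0$, and $f_v$ is positive definite. For each primitive $x\in\mathbb Z^2$ there are $\gamma_x\in\Gamma$ and $j(x)\in\{2,3,4\}$, independent of $v$, such that
$$f_v(x)-a=(\gamma_xv)_{j(x)}.\tag{$*$}$$
The three values of $j(x)$ correspond to the three nonzero classes of $x$ modulo 2.

Indeed, $f_v-a$ takes the values $v_2,v_3,v_4$ at the vertices $(1,0),(1,-1),(0,1)$ of a Farey triangle. By the parallelogram law, crossing an edge of a triangle applies $S_2$, $S_3$ or $S_4$. A final $S_1$ makes the word even if necessary.

Throughout, $\varepsilon>0$ is arbitrarily small, and implied constants depend at most on $\varepsilon$ and $\tau$. Exponents written $O(1)$ are absolute. We denote by $(a,k^\infty)$ the largest divisor of $a$ composed of primes dividing $k$.

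## (0). A random curvature quadruple

We use three known facts about $\Gamma$. Vectors carry the sup norm, and matrices the corresponding operator norm.

**(I) Growth** ([L-P], [Bo]). We have $\#\{\gamma\in\Gamma:\|\gamma\|\le R\}\gg R^{13/10}$ for $R\geq1$.

**(II) Strong approximation** ([F]). For some even $N_0$, the closure of $\Gamma$ in $\prod_pGL_4(\mathbb Z_p)$ is $\bar\Gamma=G_0\times\prod_{p\nmid N_0}G_p$. Here $G_0$ is open in $\prod_{p\mid N_0}SO_Q(\mathbb Z_p)$, and $G_p$ is the image of the spin group $SL_2(\mathbb Z[i]\otimes\mathbb Z_p)$.

In particular, $G_p$ has bounded index in $O_Q(\mathbb Z_p)$. It is also transitive on the primitive zeros of $Q$, which in the Hermitian model are the matrices $yy^*$ with $y$ unimodular.

**(III) Spectral gap** (Varjú, [B-K, Theorem A.3]). Consider the random walk with steps $S_iS_j$, where $i,j$ are independent and uniform. There is $\lambda<1$ such that, for every $d$, its transition operator has norm at most $\lambda$ on functions of mean zero on $\Gamma \bmod d$.

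Let $T$ be large, with $|v_0|\le T^{1/20}$. Choose $\gamma_0$ uniformly among the elements of $\Gamma$ of norm at most $T^{9/10}$. Independently, take $\ell=\lfloor\log T/(20\log49)\rfloor$ steps $\gamma_1,\dots,\gamma_\ell$ of the walk, and set
$$v=\gamma_\ell\cdots\gamma_1\gamma_0v_0 .$$
Since $\|S_j\|=7$, we have $|v|\le T$. For comparison, let $\bar v=gv_0$, with $g$ Haar distributed in $\bar\Gamma$.

**Lemma 1.** *There is an absolute $0<\kappa\le1$ such that, for all $w\in\mathbb Z^4$, $n\in\mathbb Z$ and $d\ge1$,*
$$\mathbb P(v=w)\ll T^{-7/6},\tag{0.1}$$
$$\mathbb P(v\equiv w \bmod d)=\mathbb P(\bar v\equiv w\bmod d)+O(T^{-\kappa}),\tag{0.2}$$
$$\mathbb P(v_1\equiv n\bmod d)\ll\min(d,T)^{-\kappa}.\tag{0.3}$$

**Proof.** Distinct elements of $\Gamma$ give distinct ordered configurations of four circles, and $P$ has finitely many circles of each curvature. So the stabilizer of $v_0$ in $\Gamma$ is finite, hence trivial. Then (0.1) follows from (I). Estimate (0.2) follows from (III), the error being at most $\lambda^\ell$.

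For (0.3) we use an escape argument of the kind found in [B-G]. Fix $k\le\ell$ and condition on everything but the last $k$ steps. Then $v_1=r\cdot w$, where $w$ is a fixed primitive vector and $r$ is the first row of the product of those $k$ steps. Thus $\|r\|_1\le49^k$.

The congruence confines $r$ to a coset of a sublattice of index $d$. Suppose $(2\cdot49^k)^4<d$. Any determinant formed from four differences of such rows is divisible by $d$ and smaller than $d$ in absolute value, so it vanishes. Hence all these rows lie in one rational affine hyperplane.

The matrix of $Q$ has square $4I$, so $\Gamma^t$ also preserves $Q$, and $Q(r)=1$. Let $p\nmid N_0$. By (II) and Witt's theorem, the orbit of $r$ modulo $p$ has $\gg p^3$ points, of which $O(p^2)$ lie in the hyperplane. By (III), the probability of the hyperplane is $\ll p^{-1}+\lambda^kp$. Take $p\asymp\lambda^{-k/2}$, and take $k\le \ell$ as large as allowed. $\square$

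**Lemma 2.** *There is an absolute integer $N_1$, composed of primes dividing $N_0$, such that for $1\le j\le4$ and $N_1\mid d$,*
$$d\,\mathbb P(\bar v_j\equiv n\bmod d)=m_{0,j}(n)\prod_{p\mid d,\ p\nmid N_0}m_p(n).\tag{0.4}$$
*Here $m_{0,j}$ has period $N_1$, and its nonzero values are $\asymp1$. The function $m_p$ has period $p$ and satisfies*
$$m_p(n)\ge\tfrac12,\qquad m_p(n)=1+O\big((n,p)p^{-2}\big).\tag{0.5}$$
*If $n$ is admissible, then $m_{0,j}(n)>0$ for some $j$.*

**Proof.** In characteristic different from 2, the equations $Q=\partial_2Q=\partial_3Q=\partial_4Q=0$ force $v=0$. By symmetry, every coordinate is therefore a submersion on the punctured cone $Q=0$.

Let $p\nmid N_0$. By (II), $\bar v$ is uniform on the primitive zeros modulo $p^k$. By Hensel's lemma, the density of $\bar v_j$ at $n$ depends only on $n \bmod p$. The congruence $AC-B^2\equiv n^2 \pmod p$ has $p^2+(\frac{-1}p)p$ solutions if $p\nmid n$, and $p^2-1$ nonzero solutions if $p\mid n$. This gives (0.5).

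At the primes dividing $N_0$, the primitive zeros form a compact set on which $G_0$ has open orbits, so there are finitely many orbits. On each orbit the invariant probability measure is a multiple of $dv/dQ$. Its image under a submersion has a locally constant density, positive exactly on the image of the orbit. This defines $m_{0,j}$, and the finiteness gives the uniformity in $v_0$.

Finally, if $n$ is admissible, then by compactness it is a coordinate of a point of $\bar\Gamma v_0$. $\square$

## (1). Representation numbers and local densities

The form $f_v$ is primitive. An odd prime dividing $A,2B,C$ would divide $a$, and hence $v$. If $A$ and $C$ were both even, all the $v_j$ would be odd, and $Q(v)=0$ would give $(\sum v_j)^2\equiv8 \pmod{16}$, which is impossible.

Replacing $f_v$ by an equivalent form, suppose $(A,2a)=1$. The Gaussian integer $\pi_1=\gcd(A,B+ia)$ then has norm $A$. With $\pi_2=(B+ia)/\pi_1$, we get $f_v(x)=|x_1\bar\pi_1+x_2\pi_2|^2$. Thus

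$$f_v\text{ is the norm form of a sublattice }\Lambda_v\subset\mathbb Z[i]\text{ of index }|a|.\tag{1.1}$$

Define the normalized representation number
$$R_v(n)=\frac{\zeta(2)|a|}{\pi}\,\#\{x\in\mathbb Z^2\text{ primitive}:\ f_v(x)-a=n\}.$$
By $(*)$, $R_v(n)>0$ implies that $n$ is a curvature.

**Lemma 3.** *Let $0<|a|\le T$ and $n>T$. Let $e(a,n)$ be the largest $e$ with $e\mid a$ and $e^2\mid n+a$. Then*
$$\mathbb E\big[1_{v_1=a}R_v(n)\big]\ll T^{-1/6}n^\varepsilon e(a,n).\tag{1.2}$$

**Proof.** Put $m=n+a$. A primitive solution of $f_v(x)=m$ is the first column of a unique $g\in SL_2(\mathbb Z)$ such that $f_v\circ g=[m,2B',C']$ with $0\le B'<m$. Since $B'^2\equiv-a^2 \pmod m$, there are $\ll n^\varepsilon e(a,n)$ such forms.

For each of them, $g$ determines $(v,x)$. Moreover $g^{-1}$ corresponds to a basis, in a fixed lattice of covolume $|a|$, whose vectors have length at most $\sqrt{2T}$.

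If such a basis exists, every nonzero lattice vector has length at least $|a|/\sqrt{2T}$. There are $\ll1+\rho^2/|a|$ primitive vectors of length $\asymp\rho$, and each has $\ll\sqrt T/\rho$ completions to such a basis. Summing over dyadic $\rho$ gives $\ll T/|a|$ bases. Now apply (0.1). $\square$

Let $\sigma_v(n;d)$ be $d$ times the proportion of primitive $x \bmod d$ with $f_v(x)-a\equiv n \pmod d$, and put
$$\alpha_v(n;d)=\sum_{e\mid d}\mu(d/e)\sigma_v(n;e).$$
Both functions are multiplicative in $d$, depend only on $(v,n) \bmod d$, and are at most $d$ in absolute value. For $j\ge1$, the function $\alpha_v(\cdot\,;p^j)$ has mean zero on each class modulo $p^{j-1}$.

**Lemma 4.** *Let $v$ be a quadruple of $P$.*

(a) *$\alpha_v(n;p^j)=0$ for $j>2\operatorname{ord}_p(2a^2)+1$.*

(b) *If $p\nmid2a$, then $|\alpha_v(n;p)|\ll(n+a,p)/p$.*

(c) *$\sigma_v(n;p^k)\ll p^i$, where $i$ is the largest integer with $p^i\mid a$, $p^{2i}\mid n+a$ and $2i\le k$. In particular, the mean square of $\sigma_v(\cdot\,;p^k)$ is $\ll1+\operatorname{ord}_pa$.*

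**Proof.** Since $f_v$ is primitive, over $\mathbb Z_p$ it is equivalent to a unit multiple of $y_1^2+a^2y_2^2$.

At a primitive point $y$, the gradient has valuation $g\le\operatorname{ord}_p(2a^2)$. The form carries uniform measure on $y+p^{g+1}\mathbb Z_p^2$ to uniform measure on a class modulo $p^{2g+1}$. This proves (a).

For (b), put $\chi=(\frac{-1}p)$. The number of nonzero solutions modulo $p$ is $p-\chi$ if $p\nmid n+a$, and $(1+\chi)(p-1)$ otherwise.

For (c), classify the primitive solutions by $t=\min(\operatorname{ord}_py_1,\operatorname{ord}_p(ay_2))$, which is at most $\operatorname{ord}_pa$.

- Solutions with $2t\ge k$ exist only if $i=\lfloor k/2\rfloor$. Their measure is at most $p^{-\lceil k/2\rceil}=p^{i-k}$.
- If $2t<k$, then $t\le i$. One of $y_1/p^t$ and $ay_2/p^t$ is a unit, and given the other it has at most four values modulo $p^{k-2t}$. The second can be a unit only when $t=\operatorname{ord}_pa$. So these solutions have measure at most $8p^{t-k}$.

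Summing over $t$ proves the pointwise bound, and the mean square bound follows from it. $\square$

## (2). Counting matrices along a progression

In this section and the next, $\|M\|^2$ denotes the sum of the squares of the entries of a $2\times2$ matrix $M$. Both numbers $\|M\|^2\pm2\det M$ are sums of squares of two linear forms in the entries, and these four forms determine $M$. Hence
$$\#\{M\in M_2(\mathbb Z):\ \det M=h,\ \|M\|^2=t\}\ll t^\varepsilon .\tag{2.1}$$
We also use the elementary bound
$$\#\{\xi\in(\mathbb Z/p^k\mathbb Z)^2:\ \xi_1^2+\xi_2^2\equiv n\}\le2(k+1)p^k.\tag{2.2}$$

Fix $h\ge1$. For compact open $E\subset M_2(\mathbb Z_p)$, let
$$\omega_p(E)=\lim_{k\to\infty}p^k\operatorname{vol}\{M\in E:\ \det M\equiv h\bmod p^k\}.$$
The product $\omega=\prod_p\omega_p$ is a measure on the matrices of determinant $h$ over $\hat{\mathbb Z}$. For a set $\mathcal M$ defined by congruences, $\omega(\mathcal M)$ denotes the measure of the set defined by the same congruences over $\hat{\mathbb Z}$.

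The integral matrices of determinant $h$ form $\sum_{d\mid h}d$ cosets $SL_2(\mathbb Z)M_0$, and the same $M_0$ represent the cosets over $\hat{\mathbb Z}$. A change of variables gives $\omega_p(SL_2(\mathbb Z_p)M_0)=|h|_p(1-p^{-2})$. Therefore
$$\text{on }SL_2(\hat{\mathbb Z})M_0,\quad\omega=\frac1{\zeta(2)h}\times(\text{Haar probability measure}).\tag{2.3}$$

**Proposition.** *Let $X$ be large, $H\ll X$ and $L=H/q\ge X^{2/3}$. Let $F$ be smooth and supported on an interval of length $O(H)$ consisting of numbers $\asymp X$, with $F^{(j)}\ll_jH^{-j}$. Let $b\in\mathbb Z$, and suppose that $h$, $m$ and $(b^2-4h^2,q)$ are at most $K\le X^{1/2}$. Let $\mathcal M=-\mathcal M$ consist of the integral matrices that lie in prescribed classes modulo $m$ and satisfy*
$$\det M=h,\qquad\|M\|^2\equiv b\pmod q .$$
*Then*
$$\sum_{M\in\mathcal M}F(\|M\|^2)=\pi^2\omega(\mathcal M)\int F+O\Big(K^{O(1)}X^\varepsilon L\,\big(X^2/L^3\big)^{1/4}\Big).\tag{2.4}$$

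We first bound the intersection of a circle and a line modulo $q$.

**Lemma 5.** *Let $\Delta,e\in\mathbb Z$, $\eta\in\mathbb Z^2$ and $J=\Delta|\eta|^2-e^2$. The system $|\xi|^2\equiv\Delta$, $\xi\cdot\eta\equiv e \pmod q$ has $\ll q^\varepsilon(J,q)$ solutions.*

**Proof.** It suffices to prove the bound $O\big((k+1)(J,p^k)\big)$ for $q=p^k$. If $p^k\mid4J$, this follows from (2.2).

Otherwise, every solution satisfies $\det(\xi,\eta)^2\equiv J \pmod {p^k}$. So the Jacobian $2\det(\xi,\eta)$ has valuation $g$, where $2g=\operatorname{ord}_p(4J)<k$. By Hensel's lemma, $\xi$ is congruent modulo $p^{k-g}$ to a transversal intersection point of the circle and the line over $\mathbb Z_p$. There are at most two such points. Hence there are at most $2p^{2g}\le8(J,p^k)$ solutions. $\square$

**Proof of the Proposition.** The set $\mathcal M$ is stable under left multiplication by the congruence group
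$$\Xi=\{\gamma\in SL_2(\mathbb Z):\ \gamma\equiv\pm I \bmod m,\ \ \gamma^t\gamma\equiv I\bmod q\}.$$
On the upper half plane $\mathbb H$, let $u(z,z')=|z-z'|^2/(4\operatorname{Im}z\operatorname{Im}z')$, so that $\|M\|^2=h(4u(Mi,i)+2)$. Let $Z$ be the multiset of points $Mi$, for $M\in\Xi\backslash\mathcal M$. For any finite multiset $Z'$, put
$$\mathcal N_{Z'}(V)=\#\{(z,z',\gamma)\in Z'\times Z'\times\Xi:\ u(z,\gamma z')\le V\}.$$

*Step 1. Counting close pairs.* We claim that for $1\le V\le X^2$,
$$\mathcal N_{\{i\}}(V)\ll X^\varepsilon(1+V/q^2),\qquad\mathcal N_Z(V)\ll K^{O(1)}X^\varepsilon(q+V).\tag{2.5}$$

If $\gamma^t\gamma=I+qE$, taking determinants gives $\operatorname{tr}E=-q\det E$. Thus $\|\gamma\|^2\equiv2 \pmod{q^2}$ on $\Xi$, and the first bound follows from (2.1).

For the second bound, we count pairs $M\in\Xi\backslash\mathcal M$, $M'\in\mathcal M$ with $u(Mi,M'i)\le V$. The matrix $\delta=hM^{-1}M'$ is integral, and
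$$\det\delta=h^2,\qquad\|\delta\|^2=2h^2+s,\qquad0\le s\le4h^2V.$$
By (2.1), each $s$ arises from $\ll X^\varepsilon$ matrices $\delta$. Fix one.

To a symmetric matrix $(p_{ij})$ attach the vector $(p_{11}-p_{22},2p_{12})$. Let $\xi$ and $\eta$ be attached to $M^tM$ and $\delta\delta^t$. Then
$$|\xi|^2=\|M\|^4-4h^2,\qquad|\eta|^2=s(s+4h^2),\qquad2\|M\delta\|^2=\|M\|^2\|\delta\|^2+\xi\cdot\eta .$$
Put $\Delta=b^2-4h^2$. Since $M\delta=hM'$, we obtain
$$|\xi|^2\equiv\Delta,\qquad\xi\cdot\eta\equiv-bs\pmod q .$$
Lemma 5 applies, with $J=\Delta|\eta|^2-b^2s^2=4h^2s(\Delta-s)$.

Each $\xi \bmod q$ comes from $\ll K^{O(1)}$ orbits $\Xi M$. Indeed, $\xi$ and $b$ determine $2M^tM$ modulo $q$. Write $M=\gamma M_0$, with at most $h^2$ choices of $M_0$. Then $2h^2\gamma^t\gamma$ is determined modulo $q$, which leaves at most $(2h^2)^3$ values of $\gamma^t\gamma \bmod q$. Each value confines $\gamma$ to at most $m^3$ cosets $\Xi\gamma$.

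Finally,
$$\sum_{0\le s\le S}(s(\Delta-s),q)\le\sum_{\substack{d_1d_2\mid q\\(d_1,d_2)\mid\Delta}}d_1d_2\Big(\frac S{[d_1,d_2]}+1\Big)\ll q^\varepsilon(KS+q).$$
Taking $S=4h^2V$ proves (2.5).

*Step 2. The spectral expansion.* Write $\int\cdots d\phi$ for summation and integration over the spectrum of $L^2(\Xi\backslash\mathbb H)$, where $\phi$ has eigenvalue $\frac14+t_\phi^2$. Put $\phi(Z')=\sum_{z\in Z'}\phi(z)$ and $k(u)=F(h(4u+2))$. The pre-trace formula [I, Theorem 7.4] gives
$$\sum_{M\in\mathcal M}F(\|M\|^2)=2\int\hat k(t_\phi)\,\phi(Z)\overline{\phi(i)}\,d\phi,\qquad\hat k(t)=4\pi\int_0^\infty k(u)P_{-\frac12+it}(1+2u)\,du.\tag{2.6}$$
By (2.3), the constant eigenfunction contributes
$$\frac{6\,|\Xi\backslash\mathcal M|}{h\,[SL_2(\mathbb Z):\Xi]}\int F=\pi^2\omega(\mathcal M)\int F.$$

By Selberg's $\frac3{16}$ theorem, every other $t_\phi$ is either real or of the form $i\vartheta_\phi$ with $0<\vartheta_\phi\le\frac14$. In these two cases, respectively,
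$$\hat k(t)\ll\frac{HX^\varepsilon}{\sqrt X}(1+|t|)^{-1/2}\Big(1+\frac{|t|H}X\Big)^{-2},\qquad\hat k(i\vartheta)\ll\frac{HX^{\varepsilon}}{\sqrt X}X^{\vartheta}.\tag{2.7}$$
For $|t|\le1$ and for imaginary $t$, this follows from $|P_{-1/2+it}(\cosh r)|\ll(1+r)e^{(|\operatorname{Im}t|-1/2)r}$. For real $|t|\ge1$, use
$$P_{-\frac12+it}(\cosh r)=2\operatorname{Re}\Big[\frac{\Gamma(it)}{\sqrt\pi\,\Gamma(\frac12+it)}\,e^{(it-\frac12)r}\,{}_2F_1\big(\tfrac12,\tfrac12-it;1-it;e^{-2r}\big)\Big].$$
The gamma quotient is $\ll|t|^{-1/2}$, and the coefficients of the series are bounded by 1. The variable $r$ lies in an interval of length $O(H/X)$ on which $e^r\asymp X/h$. Estimating directly, or after two integrations by parts, gives (2.7).

*Step 3. Spectral mean values.* Let $k_U$ be the indicator function of $u\le U$. Parseval's identity for the function $z'\mapsto\sum_{z\in Z'}\sum_\gamma k_U(u(z,\gamma z'))$ gives
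$$\int|\hat k_U(t_\phi)|^2|\phi(Z')|^2d\phi=\sum_{z,z'\in Z'}\ \sum_{\gamma\in\Xi/\pm1}(k_U*k_U)(u(z,\gamma z')).$$

First let $t_0\ge1$, and let $U$ be a small constant multiple of $t_0^{-2}$. Then $\hat k_U(t)\gg U$ for $|t|\le t_0$, while $k_U*k_U\ll U\cdot1_{u\le1}$. Hence
$$\int_{|t_\phi|\le t_0}|\phi(Z')|^2d\phi\ll t_0^2\,\mathcal N_{Z'}(1).\tag{2.8}$$

Next let $U\ge1$. Since $P_{-1/2+\vartheta}(\cosh r)\ge e^{(\vartheta-1/2)r}$, we have $\hat k_U(i\vartheta)\gg U^{1/2+\vartheta}$. The convolution $k_U*k_U$ is the area of the intersection of two discs, and it vanishes for $u>8U^2$. If the discs have radius $\rho$ and their centres are at distance $r$, the intersection lies in the disc about the midpoint whose radius $\rho'$ satisfies $\cosh\rho'=\cosh\rho/\cosh(r/2)$. So $k_U*k_U\ll U(1+u)^{-1/2}$. Summing over the exceptional eigenfunctions, we get
$$\sum_{\phi}U^{2\vartheta_\phi}|\phi(Z')|^2\ll\log(2U)\max_{1\le V\le8U^2}\frac{\mathcal N_{Z'}(V)}{\sqrt V}.\tag{2.9}$$

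*Step 4. Conclusion.* Split the real $t_\phi$ into dyadic ranges and apply Cauchy–Schwarz. By (2.5), (2.7) and (2.8), their contribution to (2.6) is
$$\ll K^{O(1)}X^\varepsilon\frac H{\sqrt X}\Big(\frac XH\Big)^{3/2}\sqrt q=K^{O(1)}X^\varepsilon L\Big(\frac{X^2}{L^3}\Big)^{1/2}.$$

For the exceptional spectrum, apply (2.9) with $(Z',U)=(\{i\},q^2)$ and with $(Z',U)=(Z,q)$. By (2.5),
$$\sum_\phi q^{4\vartheta_\phi}|\phi(i)|^2\ll X^\varepsilon,\qquad\sum_\phi q^{2\vartheta_\phi}|\phi(Z)|^2\ll K^{O(1)}X^\varepsilon q.$$
Since $q^3\ll X$, we have $X^\vartheta\ll(X/q^3)^{1/4}q^{2\vartheta}q^{\vartheta}$. By Cauchy–Schwarz, the exceptional contribution is
$$\ll K^{O(1)}X^\varepsilon\frac H{\sqrt X}\Big(\frac X{q^3}\Big)^{1/4}\sqrt q=K^{O(1)}X^\varepsilon L\Big(\frac{q^3}X\Big)^{1/4}.$$
As $q\ll X/L$, this proves (2.4). $\square$

## (3). Correlation of two forms

We first reduce Theorem 1 to a standard case. Cut $\mathcal A$ into blocks of $\lceil X^{2/3+\tau/2}\rceil$ consecutive terms. Discard the first four blocks and the last, incomplete one; this removes $O(LX^{-\tau/2})$ terms. Every remaining block starts at a point of $[X^{2/3},X]$. After renaming the parameters, it suffices to treat
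$$n\in[X,X+H],\quad n\equiv n_0\bmod q,\qquad H=qL\le X/4,\qquad L\ge X^{2/3+\tau/2},$$
with $X$ large.

Fix a smooth function $0\le W\le1$, equal to 1 on $[X,X+H]$ and supported on $[X-H,X+2H]$, with $W^{(j)}\ll_jH^{-j}$. Write
$$\sum\nolimits^*\psi=\sum_{n\equiv n_0\ (q)}W(n)\psi(n),\qquad\tilde L=\frac1q\int W\asymp L.$$
For periodic $\psi$, let $\langle\psi\rangle$ be its mean value on the class $n_0 \bmod q$. With a sufficiently small absolute constant $c_0>0$, put
$$T=X^{c_0\tau},\qquad D=T^{\kappa/10},\qquad Y=D^{\kappa/720}.\tag{3.1}$$
If $c$ is small, the hypothesis of Theorem 1 gives $|v_0|\le T^{1/20}$.

Call $v$ *good* if $(a,(2q)^\infty)\cdot(a+n_0,q)\le Y$. Each of the two factors has $\ll X^\varepsilon$ possible values, so (0.3) gives
$$\mathbb P(v\text{ is not good})\ll X^\varepsilon Y^{-\kappa/2}.\tag{3.2}$$
For two quadruples $v,v'$ with first entries $a,a'$, put
$$\mathfrak s(d,d')=\langle\alpha_v(\cdot\,;d)\,\alpha_{v'}(\cdot\,;d')\rangle.$$

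**Lemma 6.** *If $v,v'$ are good and $a\ne a'$, then $\sum_{d,d'}\mathfrak s(d,d')$ converges absolutely, and*
$$\sum_{d,d'>D}|\mathfrak s(d,d')|\ll X^\varepsilon Y^{30}\min\big(1,\ D^{-1/2}(a,a')^3\big).\tag{3.3}$$

**Proof.** For $\rho\in\{0,\frac12\}$, the sum $\sum d^\rho|\mathfrak s(d,d')|$ is the product over $p$ of
$$E_p=\sum_{j,j'\ge0}p^{\rho j}|\mathfrak s(p^j,p^{j'})|.$$
We estimate $E_p$ by Lemma 4.

*Case I: $p\nmid2q$.* By orthogonality, only the terms with $j=j'$ survive.

- If $p\nmid aa'(a-a')$, then $E_p=1+O(p^{-3/2})$ by (a) and (b).
- If $p\mid aa'(a-a')$ but $p\nmid(a,a')$, then $j\le1$. One factor is bounded and the other has mean absolute value $O(1/p)$. Hence $E_p\ll1$.
- If $p^g\,\|\,(a,a')$ with $g\ge1$, then $j\le4g+1$. Orthogonality, Cauchy–Schwarz and (c) give $E_p\ll p^{6\rho g}(1+\operatorname{ord}_p(aa'))$.

*Case II: $p\mid2q$.*

- If $p\nmid2aa'(a+n_0)(a'+n_0)$, then $E_p\ll1$ by (a) and (b).
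- Otherwise, (a) and the bound $|\alpha_v(n;d)|\le d$ give $E_p\ll p^{6\operatorname{ord}_p(aa')+8}$. Since $v$ and $v'$ are good, the product of these powers is $\ll Y^{28}$.

Hence $\sum d^\rho|\mathfrak s(d,d')|\ll X^\varepsilon Y^{28}(a,a')^{6\rho}$, which implies (3.3). $\square$

**Lemma 7.** *Let $v,v'$ be good, with $a\ne a'$. Then*
$$\sum\nolimits^*R_vR_{v'}=\tilde L\sum_{d,d'}\mathfrak s(d,d')+O(LT^{-2}).\tag{3.4}$$
*For any good $v$, and any $\psi$ of period $d\le T^2$ with $|\psi|\le1$,*
$$\sum\nolimits^*R_v\psi=\tilde L\,\langle\sigma_v(\cdot\,;qd)\psi\rangle+O(LT^{-2}).\tag{3.5}$$

**Proof.** Suppose $h=a-a'>0$. By (1.1), the left side of (3.4) counts primitive vectors $\beta\in\Lambda_v$ and $\beta'\in\Lambda_{v'}$ with $|\beta|^2=n+a$ and $|\beta'|^2=n+a'$. The count is multiplied by $\zeta(2)^2|aa'|/\pi^2\ll T^2$. Put
$$M=\begin{pmatrix}\beta_1+\beta_1'&\beta_2+\beta_2'\\ \beta_2'-\beta_2&\beta_1-\beta_1'\end{pmatrix},\qquad\text{so that}\quad\det M=h,\quad\|M\|^2=4n+2a+2a'.$$
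This linear map has determinant $\pm4$, and its image is defined by parity conditions. The condition $n\equiv n_0 \pmod q$ becomes $\|M\|^2\equiv b \pmod{4q}$, with $b=4n_0+2a+2a'$. Note that
$$b^2-4h^2=16(a+n_0)(a'+n_0),\qquad\text{so}\quad(b^2-4h^2,4q)\le16Y^2.$$

We detect primitivity by summing $\mu(e)\mu(e')$ over the pairs with $\beta\in e\Lambda_v$ and $\beta'\in e'\Lambda_{v'}$.

The terms with $e>T^{12}$ require $e^2\mid n+a$, and then $(e^2,q)\le Y$. By the divisor bound, they contribute
$$\ll T^2X^\varepsilon\sum_{T^{12}<e\ll\sqrt X}\Big(\frac{LY}{e^2}+1\Big)\ll LT^{-2}.\tag{3.6}$$
The same holds for $e'>T^{12}$.

For $e,e'\le T^{12}$, apply the Proposition with modulus $4q$, with $m=2|aa'|ee'$ and $K=T^{30}$, and with $F(t)=W((t-2a-2a')/4)$. The total error is $\ll T^{O(1)}X^{\varepsilon-3\tau/8}L$, which is $\ll LT^{-2}$ if $c_0$ is small.

Next we complete the sum of the main terms. By (2.3), a class of matrices modulo $k$ has $\omega$-measure $\ll h^4k^{-3}$. By (2.2), prescribing $|\beta|^2$ modulo $k$ therefore leaves measure $\ll h^4k^{-1+\varepsilon}$.

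The term $(e,e')$ prescribes $|\beta|^2$ modulo $k=[q,e^2,e'^2]$. It is empty unless $(q,e^2)\mid a+n_0$, $(q,e'^2)\mid a'+n_0$ and $(e^2,e'^2)\mid h$. In that case $k\gg qe^2e'^2T^{-3}$. So the series of main terms converges absolutely, and its normalized tail is $\ll X^\varepsilon LT^{9-12}\ll LT^{-2}$.

The completed main term is $\zeta(2)^2|aa'|\,\omega(\mathcal M)\cdot4\int W$, where $\mathcal M$ is now defined by primitivity at every prime together with the congruence on $n$. Pull $\omega_p$ back to the variables $x,x'$ of the two forms. For large $k$ this gives
$$\omega_p(\mathcal M)=|4aa'q|_p\,(1-p^{-2})^2\,\langle\sigma_v(\cdot\,;p^k)\sigma_{v'}(\cdot\,;p^k)\rangle.$$
Multiplying over $p$ proves (3.4).

For (3.5), use the same Möbius inversion and (3.6). For $e\le T^{12}$, we must evaluate $\sum_{\beta\in\mathbb Z[i]}\Psi(\beta)W(|\beta|^2-a)$, where $\Psi$ records the congruence conditions and the factor $\psi$. This function has period $k=|a|eqd\le T^{15}q$, and by (2.2) its mean absolute value is $\ll q^{-1+\varepsilon}$.

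The weight is supported on an annulus of width $\asymp H/\sqrt X$, which exceeds $k$. The annulus meets $O(H/k^2)$ squares of a grid of side $k$, and on each of them the weight varies by $O(k\sqrt X/H)$. So the sum equals $\pi\int W$ times the mean of $\Psi$, with error $O(T^{15}X^{1/2+\varepsilon})$. This error is negligible, even after summing over $e$ and normalizing.

For every $e$, (2.2) shows that the mean of $|\Psi|$ is $\ll Y(qe^2)^{-1+\varepsilon}$. The sum over $e$ may therefore be completed as before, which gives (3.5). $\square$

## (4). The variance

Put $\sigma_v^\flat(n)=\sum_{d\le D}\alpha_v(n;d)$, so that $|\sigma^\flat_v|\le D^2$. Define
$$R(n)=\mathbb E\big[1_{v\text{ good}}R_v(n)\big],\qquad S(n)=\mathbb E\big[1_{v\text{ good}}\,\sigma_v^\flat(n)\big].$$
We show that
$$\sum\nolimits^*(R-S)^2\ll X^\varepsilon LY^{-30}.\tag{4.1}$$
The left side is the expectation, over independent $v,v'$ and restricted to good pairs, of
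$$\mathcal C(v,v')=\sum\nolimits^*(R_v-\sigma_v^\flat)(R_{v'}-\sigma_{v'}^\flat).$$

**Case I: $a\ne a'$.** Expand the product into four terms. The first is given by (3.4). The two mixed terms are given by (3.5), since $\mathfrak s(d,d')=0$ unless $d\mid qd'$, and hence
$$\langle\sigma_v(\cdot\,;qd')\,\alpha_{v'}(\cdot\,;d')\rangle=\sum_d\mathfrak s(d,d').$$
By periodicity, the last term is $\tilde L\sum_{d,d'\le D}\mathfrak s(d,d')+O(D^6)$. Altogether,
$$\mathcal C(v,v')=\tilde L\sum_{d,d'>D}\mathfrak s(d,d')+O(D^2LT^{-2}).$$

Fix $v$ and apply (0.3) to each divisor of $a$. This shows that $(a,a')>D^{1/12}$ with probability $\ll X^\varepsilon D^{-\kappa/12}$. By (3.3) and (3.1), Case I contributes
$$\ll X^\varepsilon LY^{30}D^{-\kappa/12}=X^\varepsilon LY^{-30}.$$

**Case II: $a=a'$.** Let $v$ be good, let $e\mid a$, and put $e_1=e/(e,(2q)^\infty)\ge e/Y$. By Lemma 4(c),
$$\langle\sigma_v(\cdot\,;qe^2)\,1_{e^2\mid n+a}\rangle\le\sigma_v(n_0;q)\,\frac{\sigma_v(-a;e_1^2)}{e_1^2}\ll\frac{X^\varepsilon Y^2}e.$$
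Apply (3.5), multiply by $e$, and sum over $e\mid a$. We get
$$\sum\nolimits^*R_v(n)\,e(a,n)\ll X^\varepsilon Y^2L.\tag{4.2}$$

Averaging over $v'$ by Lemma 3, the terms $R_vR_{v'}$ contribute $\ll X^\varepsilon Y^2T^{-1/6}L$. By (0.3), $\mathbb P(a=a')\ll T^{-\kappa}$. So by (4.2), the other three terms contribute $\ll X^\varepsilon D^4Y^2T^{-\kappa}L$. Both bounds are smaller than the right side of (4.1), which is therefore proved.

## (5). The averaged singular series

It remains to bound $S(n)$ from below at every individual $n\asymp X$ that passes the local conditions.

By $(*)$ and the invariance of Haar measure,
$$\mathbb E\,\sigma_{\bar v}(n;d)=\frac d3\sum_{j=2}^4\mathbb P(\bar v_j\equiv n\bmod d).$$
By Lemma 2, $\mathbb E\,\alpha_{\bar v}(n;d)$ therefore vanishes unless $d=d_0d_1$, with $d_0\mid N_1$ and $d_1$ squarefree and prime to $N_0$. In that case it is $\ll\prod_{p\mid d_1}|m_p(n)-1|$. Its sum over all $d$ is
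$$m(n)=\frac{m_{0,2}(n)+m_{0,3}(n)+m_{0,4}(n)}3\prod_{p\nmid N_0}m_p(n).$$
By (0.5), the terms with $d>D$ contribute
$$\ll D^{-1/2}\prod_{p\nmid N_0}\big(1+p^{1/2}|m_p(n)-1|\big)\ll X^\varepsilon D^{-1/2}.$$
For $d\le D$, (0.2) allows us to replace $\bar v$ by $v$, with error $O(d^5T^{-\kappa})$. Hence
$$\mathbb E\,\sigma_v^\flat(n)=m(n)+O(X^\varepsilon D^{-1/2}).\tag{5.1}$$

We now remove the quadruples that are not good. There are $\ll X^\varepsilon$ integers $d\le D$ composed of primes dividing $2a(n+a)$. Lemma 4 thus gives
$$|\sigma_v^\flat(n)|\ll X^\varepsilon\max\{e:\ e\mid a,\ e^2\mid n+a,\ e^2\le D\}.$$
Every such $e$ divides $n$. So by (0.2) and (0.4),
$$\mathbb E|\sigma_v^\flat(n)|^2\ll X^\varepsilon\sum_{e\mid n,\ e^2\le D}e^2\,\mathbb P(a\equiv-n\bmod e^2)\ll X^\varepsilon(1+D^4T^{-\kappa})\ll X^\varepsilon .$$
Cauchy–Schwarz, (3.2) and (5.1) now give
$$S(n)=m(n)+O(X^\varepsilon Y^{-\kappa/4}).\tag{5.2}$$

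**Proof of Theorem 1.** Consider the integers $n$ in the progression of §3 with $m_{0,j}(n)>0$ for some $j\in\{2,3,4\}$. For these, Lemma 2 gives $m(n)\gg X^{-\varepsilon}$. Since $Y$ is a fixed power of $X$, (5.2) gives $S(n)\gg X^{-\varepsilon}$.

If such an $n$ is not a curvature, then $R(n)=0$. By (4.1), this happens for $\ll X^\varepsilon LY^{-30}$ values of $n$.

Every other admissible $n$ has $m_{0,1}(n)>0$. To treat these, interchange the first two entries of $v_0$ and repeat the argument. Permutations of the coordinates normalize $\Gamma$, so the set of curvatures does not change.

Since $Y=X^{c_0\kappa^2\tau/7200}$, the theorem follows for a sufficiently small absolute $c$. $\square$

## (6). Prime curvatures

**Proof of Theorem 2.** Apply Theorem 1 to the integers of $[X,X+H]$, viewed as a progression in $[1,2X]$. For some $\eta=\eta(\theta)>0$, at most $O(HX^{-\eta})$ admissible primes in this interval fail to be curvatures.

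The prime number theorem for a fixed reduced residue class holds in intervals of length $H\geq X^\theta$ whenever $\theta>\frac35$, by the zero density estimates of [M]. Hence the interval contains $(\frac s8+o(1))H/\log X$ admissible primes. Subtracting the exceptions proves the theorem. $\square$

**Remark.** By [HKRS], $s$ is 1 or 2. Theorem 2 therefore shows that consecutive prime curvatures $p<p'$ of a given packing satisfy $p'-p\ll_{P,\varepsilon}p^{2/3+\varepsilon}$. Likewise, Theorem 1 shows that for $q\le X^{1/3-\tau}$, each class modulo $q$ contains $O_{P,\tau}(X^{1-\eta}/q)$ admissible primes up to $X$ that are not curvatures, for some $\eta=\eta(\tau)>0$.

## References

[B] J. Bourgain, *Integral Apollonian circle packings and prime curvatures*, J. Anal. Math. 118 (2012).

[B-F] J. Bourgain, E. Fuchs, *A proof of the positive density conjecture for integer Apollonian circle packings*, J. Amer. Math. Soc. 24 (2011).

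[B-G] J. Bourgain, A. Gamburd, *Expansion and random walks in $SL_d(\mathbb Z/p^n\mathbb Z)$: II*, J. Eur. Math. Soc. 11 (2009).

[B-K] J. Bourgain, A. Kontorovich, *On the local-global conjecture for integral Apollonian gaskets*, with an appendix by P. Varjú, Invent. Math. 196 (2014); arXiv:1205.4416.

[Bo] D. Boyd, *The sequence of radii of the Apollonian packing*, Math. Comp. 39 (1982).

[DFI] W. Duke, J. Friedlander, H. Iwaniec, *Equidistribution of roots of a quadratic congruence to prime moduli*, Ann. of Math. 141 (1995).

[F] E. Fuchs, *Strong approximation in the Apollonian group*, J. Number Theory 131 (2011).

[F-S] E. Fuchs, K. Sanden, *Some experiments with integral Apollonian circle packings*, Exp. Math. 20 (2011).

[FSZ] E. Fuchs, K. Stange, X. Zhang, *Local-global principles in circle packings*, Compos. Math. 155 (2019).

[GLMWY] R. Graham, J. Lagarias, C. Mallows, A. Wilks, C. Yan, *Apollonian circle packings: number theory*, J. Number Theory 100 (2003).

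[G-M1] L. Grimmelt, J. Merikoski, *Twisted correlations of the divisor function via discrete averages of $SL_2(\mathbb R)$ Poincaré series*, arXiv:2404.08502.

[G-M2] L. Grimmelt, J. Merikoski, *Weighted averages of $SL_2(\mathbb R)$ automorphic kernel, Part I*, preprint (2025).

[HKRS] S. Haag, C. Kertzer, J. Rickards, K. Stange, *The local-global conjecture for Apollonian circle packings is false*, Ann. of Math. 200 (2024).

[I] H. Iwaniec, *Spectral methods of automorphic forms*, 2nd ed., AMS, 2002.

[L-P] P. Lax, R. Phillips, *The asymptotic distribution of lattice points in Euclidean and non-Euclidean spaces*, J. Funct. Anal. 46 (1982).

[M] H. Montgomery, *Topics in multiplicative number theory*, Lecture Notes in Math. 227, Springer, 1971.

[S] P. Sarnak, *Letter to J. Lagarias about integral Apollonian packings* (2007).

[S-X] P. Sarnak, X. Xue, *Bounds for multiplicities of automorphic representations*, Duke Math. J. 64 (1991).
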